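\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\move}{\operatorname{move}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\arr}{\operatorname{arr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\title{Near-Tight Bounds for $k$-Server with Time Windows\\ and an $O(\log D)$ Bound for Multi-Level Aggregation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the $k$-server problem with time windows, each request must be visited by a server between its release time and its deadline. On a weighted star this is weighted paging with time windows, for which Naor and Tsachor~\cite{NT26} and Born, Disser, and Thelen~\cite{BDT26} recently obtained the optimal ratio $O(\log k)$. For general $n$-point metrics of aspect ratio $\Delta$, the best known ratios were $\operatorname{polylog}(n\Delta)$ and $O(k\log^5 n)$.

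We prove a randomized ratio of $O(\log k\log D)$ on every hierarchically separated tree that has at most $D$ light edges on each root-to-leaf path. Weighted paging is the case $D=1$. On general metrics we obtain $O(\log k\log n\log\log n)$, which is within a factor $O(\log\log n)$ of the worst-case lower bound when $k=n^{\Omega(1)}$. The main step is a randomized $O(\log D)$-competitive algorithm for multi-level aggregation with deadlines on arbitrary trees of depth $D$. The best previous ratio for that problem was $D$.
\end{abstract}

\section{Introduction}

In the \emph{classical $k$-server problem}, $k$ servers move in a metric space with $n$ points. Requests for points arrive one at a time, each must be visited immediately, and the objective is the total distance traveled. Weighted paging is the special case in which the metric is a weighted star.

The randomized competitive ratio is $\Theta(\log k)$ for paging~\cite{F91} and for weighted paging~\cite{BBN12}. On hierarchically separated trees (HSTs), Bubeck et al.~\cite{BCLLM18} obtained $O(\log^2k)$. A recent preprint~\cite{OAI26} gives an $O(\log k)$ allocation theorem for HSTs and uses it to obtain $O(\log^2k)$ on all metrics. In the other direction, Bubeck, Coester, and Rabani~\cite{BCR23} proved a lower bound of $\Omega(\log k)$ on every metric with more than $k$ points, and of $\Omega(\log^2k)$ on some metrics with $k+1$ points. This paper concerns two problems in which requests may wait.

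\paragraph*{$k$-server with time windows.}
Here a request comes with a deadline and may be visited at any time up to that deadline. The classical lower bounds still apply. Azar et al.~\cite{AGGP17} gave an $O(k\log^5n)$-competitive algorithm for general metrics. Gupta, Kumar, and Panigrahi~\cite{GKP21} obtained $\operatorname{polylog}(n\Delta)$, where $\Delta$ is the aspect ratio. For a single server, Touitou~\cite{Tou23} obtained $O(\log n)$.

For weighted paging, Gupta et al.~\cite{GKP20} proved a ratio of $O(\log k\log n)$. Naor and Tsachor~\cite{NT26} and, independently, Born, Disser, and Thelen~\cite{BDT26} improved it to the optimal $O(\log k)$. Both proofs are specific to stars.

\paragraph*{Multi-level aggregation.}
In multi-level aggregation with deadlines (MLA-D), requests with time windows arrive at the nodes of a rooted, node-weighted tree of depth $D$. An \emph{order} is a subtree containing the root. It costs its total weight and serves all pending requests at its nodes. Depth two is the joint replenishment problem, on which the proof in~\cite{NT26} rests.

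Bienkowski et al.~\cite{B20} introduced the online problem and gave ratios exponential in $D$. Buchbinder et al.~\cite{BFNT17} obtained $O(D)$, and the best known ratio is $D$; see Ahmadian et al.~\cite{A26}. These algorithms are deterministic. We know of no $o(D)$ bound for randomized algorithms, and of no super-constant lower bound.

All our guarantees are in expectation against an oblivious adversary. Inside $O(\cdot)$, the expression $\log x$ means $\ln(2+x)$.

\subsection{Our contribution}

In a rooted tree, declare at most one child of each node \emph{heavy} and all other children \emph{light}. The \emph{light depth} is the largest number of light nodes on a root-to-leaf path, for the best such choice. It is at most the depth, and at most $\log_2n$ if there are $n$ leaves.

\begin{theorem}\label{thm:tree}
On every HST of light depth at most $D$, there is a randomized $O(\log k\log D)$-competitive algorithm for $k$-server with time windows.
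\end{theorem}

A weighted star is, up to constant distortion, an HST of light depth one. Theorem~\ref{thm:tree} therefore contains the $O(\log k)$ bound of~\cite{NT26,BDT26} for weighted paging with time windows. It extends that bound to all HSTs of bounded light depth, where it is tight by~\cite{BCR23}.

\begin{theorem}\label{thm:metric}
On every $n$-point metric, there is a randomized $O(\log k\log n\log\log n)$-competitive algorithm for $k$-server with time windows.
\end{theorem}

Together with~\cite{BCR23}, this places the worst-case ratio on $n$-point metrics between $\Omega(\log^2n)$ and $O(\log^2n\log\log n)$. Both theorems rest on an aggregation algorithm, which also gives the following.

\begin{theorem}\label{thm:mla}
On every node-weighted tree of depth $D$, there is a randomized $O(\log D)$-competitive algorithm for MLA-D, with no additive term.
\end{theorem}

The ideal statement would be Theorem~\ref{thm:tree} without the factor $\log D$, which would make Theorem~\ref{thm:metric} tight in the worst case. We do not know whether it holds. The same factor separates Theorem~\ref{thm:mla} from a constant ratio for MLA-D. Unlike~\cite{NT26,BDT26}, we do not treat general delay functions. Our algorithms are obtained through the minimax theorem, and we make no claim about their running time. For $k=1$ on general metrics, the bound of~\cite{Tou23} remains better than ours.

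\subsection{Technical overview}

\paragraph{Separating the trajectory from the excursions.}
We adopt the decomposition of Naor and Tsachor~\cite{NT26}. One algorithm chooses where the servers stand at the end of each step. A second one completes this trajectory with round trips that serve requests. For stars, the completion problem is a form of joint replenishment. For trees, it is a form of MLA-D inside the subtrees that currently contain no server.

As in~\cite{KMPS26,OAI26}, we assume that the input comes from a known distribution and work with conditional probabilities. The trajectory then comes from the allocation method of~\cite{OAI26}. What is new in this paper is the completion algorithm.

\paragraph{Progress against a reference schedule.}
Fix a good offline schedule. Let $N_v$ be the next time it visits node $v$, and let $F_v$ be the conditional distribution function of $N_v$. Let $e_v$ be the earliest deadline that we still have pending below $v$. Once $e_v\ge N_v$, this inequality persists until the schedule visits $v$. Raising $F_v(e_v)$ is therefore progress, and only one unit of progress is possible per visit.

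To make progress at $v$ we must enter some of its children. Each of them needs progress of its own, and so on down the tree. Giving each level a $1/D$ share of the probability range would lead to the ratio $O(D)$.

\paragraph{One exponential overshoot.}
Instead, we grow the order along shortest paths, with lengths measured in probability, and stop at a single exponential radius of rate $\Lambda$. This use of memorylessness comes from low-diameter decompositions~\cite{Bar96,MPX13}. Every node that is reached makes expected progress $\Omega(1/\Lambda)$, unless $F_u(e_u)$ is already large at that node $u$.

In the exceptional case, reaching $u$ is $e^{\Omega(\Lambda)}$ times less likely than reaching a certain ancestor $a$. Moreover, the next visit to $a$ reveals a constant amount of information about the next visit to $u$. Such information can be revealed only a few times. This leaves $\operatorname{poly}(D)$ opportunities for an exception per visit to $u$, so $\Lambda=O(\log D)$ suffices.

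\paragraph*{Organization.}
Section~\ref{sec:model} sets up the model. Section~\ref{sec:reduction} reduces the three theorems to a statement about aggregation, which is proved in Section~\ref{sec:aggregation}. Appendices~\ref{app:fractional} and~\ref{app:rounding} construct the trajectory.

\section{Our Model and Approach}\label{sec:model}

\subsection{$k$-Server with Time Windows}

An input is a finite set of requests. A request consists of a point and a \emph{window} $[s,e]$ of positive integers, and is revealed at step $s$. In each step the servers may make any number of moves. A request is served if some server is at its point at some moment of a step in its window. An algorithm is $\alpha$-competitive if its expected cost is at most $\alpha\cdot\OPT+b$, where $b$ does not depend on the input.

\paragraph{Trees.}
By an HST we mean a rooted tree $\T$ in which the edge above a node $v$ of depth $i$ has length $w_v=8^{-i}w$, for some fixed $w>0$. The points are the leaves, which may lie at different depths. We write $\T_v$ for the subtree rooted at $v$. Sums involving $w_v$ exclude the root.

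Rounding distances to powers of $8$ turns any HST in the usual sense into such a tree, with constant distortion and with light depth at most its original depth. For a weighted star, take a path of heavy nodes and attach each page as a light leaf, at the depth where its edge length matches its rounded weight.

We allow servers to stand at internal nodes. By the triangle inequality, real servers can follow such a solution lazily at no extra cost.

\subsection{Known Input Distributions}

\begin{lemma}\label{lem:minimax}
Suppose that for every finitely supported distribution on inputs, some online algorithm has expected cost at most $\alpha\,\E[\OPT]+b$. Then a single randomized online algorithm has expected cost at most $\alpha\cdot\OPT+b$ on every input. The same holds for MLA-D.
\end{lemma}
\begin{proof}
In each step it suffices to choose the set of points visited and the final configuration (for MLA-D, the order), so there are finitely many choices. Moves made while no request is pending can be postponed, and we forbid them. A randomized algorithm assigns to each history a distribution on the choices that serve all requests then due. The algorithms thus form a compact product of simplices, on which the expected cost of any fixed input is continuous.

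By the minimax theorem, for every finite set of inputs some algorithm meets the bound on all of them. By compactness, some algorithm meets it on all inputs.
\end{proof}

From now on we fix such a distribution and a horizon $T$ that bounds all deadlines. Let $\F_t$ be generated by the requests released up to step $t$. We will use the following standard bound on how much a conditional expectation can move.

\begin{lemma}\label{lem:learning}
Let $(\G_t)$ be a filtration. Let $Z_t\in\{0,1\}^m$ be random vectors, not necessarily adapted, and put $z_t=\E[Z_t\mid\G_t]$. Let $\hat z$ be adapted, with $\hat z_0=z_0$ and $\hat z_t\in\{\hat z_{t-1},z_t\}$. Then
\[
\E\sum_t\|\hat z_t-\hat z_{t-1}\|_2^2\le m+\E\sum_t\|Z_t-Z_{t-1}\|_1 .
\]
\end{lemma}
\begin{proof}
The potential $\|Z-\hat z\|_2^2$ is nonnegative and initially at most $m$. Changing $Z_{t-1}$ to $Z_t$ raises it by at most $\|Z_t-Z_{t-1}\|_1$. Then changing $\hat z_{t-1}$ to $\hat z_t$ lowers its conditional expectation given $\G_t$ by exactly $\|\hat z_t-\hat z_{t-1}\|_2^2$.
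\end{proof}

\subsection{Our Approach}

A \emph{trajectory} $C=(C_t)$ is a sequence of server configurations, and $\move(C)$ is the cost of following it.

\paragraph{Occupied nodes.}
A node $v$ is \emph{occupied} at step $t$ if $C_t$ has a server in $\T_v$, and \emph{vacant} otherwise. By convention, every node is occupied at step $0$. Let $\arr(v)$ count the steps at which $v$ changes from vacant to occupied.

\paragraph{Ticks.}
Step $t$ is a \emph{tick} of $v$ if some request in $\T_v$ with deadline $t$ was released strictly after the previous tick of $v$, or after step $0$ if there is none. Ticks depend only on the input, and are recognized when they occur. The window of every request in $\T_v$ contains a tick of $v$: if no earlier step of the window is a tick, then its deadline is one.

\paragraph{Events.}
Step $t$ is an \emph{event} of $v$ if $v$ is vacant at $t$, and either $t$ is a tick of $v$ or $v$ was occupied at $t-1$. Let $\ev(v)$ be the number of events of $v$. We will pay for all round trips through $v$ with these events.

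\subsection{A Trajectory from Prior Work}

Fix an optimal solution for each input. Let $Y_v(t)$ be the number of its servers in $\T_v$ at the end of step $t$.

\begin{lemma}\label{lem:trajectory}
On every HST there is a randomized online trajectory $C$ with $\E[\move(C)]\le O(\log k)\,\E[\OPT]+b$, where $b$ depends only on the tree and $k$, such that for all $v$ and $t\geq1$,
\[
\Pr[v\text{ is vacant at }t\mid\F_t]\le4\Pr[Y_v(t)=0\mid\F_t].
\]
\end{lemma}

This is essentially the tree allocation theorem of~\cite{OAI26}, followed by the balanced rounding of~\cite{BBMN15}, and we claim no novelty for it. That theorem is stated for a requested leaf, whereas we need the inequality for every subtree. We therefore give a full proof in the appendices.

\section{A Reduction for Completing Server Trajectories}\label{sec:reduction}

\subsection{Defining the Aggregation Instance}

Let the input and a trajectory $C$ have any finitely supported joint distribution, and let $C_t$ be revealed at step $t$. Requests at occupied leaves are served for free.

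A \emph{top} is a vacant node whose parent is occupied. At each step, for each top $r$, we may place one \emph{order with top $r$}. This is a subtree of $\T_r$ that contains $r$. It serves the pending requests at the leaves of $\T$ that it contains.

Let $\G_t$ be generated by $\F_t$, by $C_1,\dots,C_t$, and by the random choices made for the orders before step $t$. For a stopping time $\sigma$, the \emph{$v$-period from $\sigma$} consists of the steps from $\sigma$ up to, but not including, the first event of $v$ after $\sigma$.

The next theorem does not involve edge lengths, and holds for every rooted tree.

\begin{theorem}\label{thm:aggregation}
Suppose that every root-to-leaf path has at most $D\ge1$ light nodes. There is a randomized online rule for placing orders that meets all deadlines, orders only nodes with a pending request in their subtree, and satisfies the following for some $L=O(\log D)$.
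\begin{enumerate}[label=(\alph*)]
\item For every light node $u$ and stopping time $\sigma$, the expected number of orders containing $u$ in the $u$-period from $\sigma$, given $\G_\sigma$, is at most $L$.
\item For every heavy node $r$ with parent $p$, the expected number of orders with top $r$ is at most $8\,\E[\ev(r)+\arr(p)]$.
\end{enumerate}
\end{theorem}

We prove it in Section~\ref{sec:aggregation}. The rest of this section derives the main results from it.

\subsection{Upper Bounding the Events}

\begin{lemma}\label{lem:events}
The trajectory of Lemma~\ref{lem:trajectory} satisfies
\[
\E\sum_vw_v\ev(v)\le\E[\move(C)]+4\,\E[\OPT]+\sum_vw_v .
\]
\end{lemma}
\begin{proof}
An event after step $1$ at which $v$ becomes vacant costs $w_v$ in $\move(C)$. Events at step $1$ contribute at most $\sum_vw_v$.

The remaining events are ticks at which $v$ is vacant. Whether $t$ is a tick is $\F_t$-measurable. By Lemma~\ref{lem:trajectory}, the expected number of these events is at most four times the expected number of ticks $t$ with $Y_v(t)=0$. At such a tick, the optimum has served a request in $\T_v$ released after the previous tick, and has then left $\T_v$. So it has crossed the edge above $v$ since the previous tick.
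\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
We follow the trajectory of Lemma~\ref{lem:trajectory} and execute each order of Theorem~\ref{thm:aggregation} by a round trip. If the order has top $r$, then some server is within distance $2w_r$ of the parent of $r$. Lengths decrease geometrically along each path of heavy nodes. Hence the trip costs $O(w_r+\sum_uw_u)$, where $u$ ranges over the light nodes of the order.

Every step at which a light node $u$ is vacant lies in a $u$-period that starts at an event of $u$. By~(a), $u$ belongs to at most $L\,\E[\ev(u)]$ orders in expectation. For heavy tops we use~(b). Each node has at most one heavy child, and $\sum_pw_p\arr(p)\le\move(C)$. The total expected cost is therefore
\[
O(\log D)\cdot\E\Big[\move(C)+\sum_vw_v\ev(v)\Big].
\]
Lemmas~\ref{lem:trajectory} and~\ref{lem:events} bound this by $O(\log k\log D)\,\E[\OPT]+b'$, where $b'$ does not depend on the distribution. Lemma~\ref{lem:minimax} completes the proof.
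\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metric}]
By~\cite{FRT04}, every $n$-point metric embeds into a finitely supported random HST with $n$ leaves, so that no distance shrinks and each grows by a factor $O(\log n)$ in expectation. Sample such a tree and apply Theorem~\ref{thm:tree} with $D\le\log_2n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mla}]
Add a new root above the tree, and move the requests of each node to a new pendant leaf of weight zero. Declare all non-root nodes light, and let only the new root be occupied. The orders of Theorem~\ref{thm:aggregation} are then orders for MLA-D.

Suppose that $u$ has $m_u$ ticks. They end $m_u$ disjoint windows in $\T_u$, so $\OPT\ge\sum_uw_um_u$. If $\T_u$ receives no request, then $u$ is never ordered. Otherwise $m_u\ge1$, and every order containing $u$ lies in a $u$-period that starts at the first release in $\T_u$ or at a tick. There are at most $2m_u$ such periods. By~(a), the expected cost is at most $2L\,\E[\OPT]$. Apply Lemma~\ref{lem:minimax} with $b=0$.
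\end{proof}

\section{Aggregation below a Moving Trajectory}\label{sec:aggregation}

We now prove Theorem~\ref{thm:aggregation}. We call the pair consisting of the input and the trajectory a \emph{scenario}.

\subsection{A Reference Schedule}

For each scenario we define a set $V_v\subseteq\{1,\dots,T\}$ of \emph{visits} to each node $v$. These sets depend on the future, and the algorithm uses only their conditional distribution. Let $O_v$ be the set of steps $t$ such that $v$ is occupied at $t-1$ or at $t$. In particular, $1\in O_v$. Every step is a visit to the root. For a node $v$ with parent $p$, we proceed as follows.
\begin{itemize}
\item If $v$ is light, then $V_v$ consists of $O_v$ and of the following steps. For every tick $s$ of $v$ at which $v$ is vacant, take the last element of $V_p$ that is at most $s$, and the first element of $V_p$ that is at least $s$, if there is one.
\item If $v$ is heavy, then $V_v$ is $V_p$ with the \emph{idle} steps removed. Step $t$ is idle if $v$ is a top at both $t-1$ and $t$, and $t$ is not a tick of $v$.
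\end{itemize}
Let $N_v(t)$ be the first element of $V_v$ strictly after $t$, or $\infty$ if there is none.

\begin{lemma}\label{lem:reference}
For every node $v$ with parent $p$, the following hold.
\begin{enumerate}[label=(\roman*)]
\item $O_v\subseteq V_v\subseteq V_p$. In particular, $N_p(t)\le N_v(t)$.
\item The window of every request in $\T_v$ meets $V_v$.
\item If $v$ is light, is vacant at $t'$, and has no event in $(t,t']$, then $|V_v\cap(t,t']|\le2$.
\item The value $N_v(t)$ is determined by the history up to the $(2D+2)$-th event of $v$ after $t$, or up to step $T$ if there is no such event.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows by induction from $O_v\subseteq O_p$, since no step of $O_v$ is idle.

For (ii), the window contains a tick $s$ of $v$ and, by induction, a step $y\in V_p$. Suppose that $v$ is light. If $v$ is occupied at $s$, then $s\in O_v$. Otherwise the window contains one of the two steps added for $s$.

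Suppose that $v$ is heavy. If $p$ is occupied throughout the window, then $s\in V_v$. If $p$ is vacant throughout, then $y\in V_v$. Otherwise $p$ changes its status at some step of the window, and that step lies in $O_p$ and is not idle.

For (iii), $v$ is vacant throughout $[t,t']$. So $(t,t']$ contains no element of $O_v$ and no tick of $v$. Ticks up to $t$ can contribute only the first element of $V_p$ after $t$. Ticks after $t'$ can contribute only the last element of $V_p$ up to $t'$.

For (iv), the history up to $T$ determines the scenario. So let $\tau_1<\dots<\tau_{2D+2}$ be the first events of $v$ after $t$, and consider all scenarios that share the history up to $\tau_{2D+2}$. In each of them, every interval $[\tau_{2i-1},\tau_{2i}]$ meets $V_v$. Indeed, if $v$ becomes vacant at one of the endpoints, that endpoint lies in $O_v$. Otherwise both endpoints are ticks, so the interval contains a window and (ii) applies. By (i), these intervals also meet the visits of every ancestor of $v$.

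Now walk from the root down to $v$. Let $a$ be a node on this path, with parent $q$. If $a$ is heavy, then $V_a\cap[1,x]$ is determined by $V_q\cap[1,x]$ and the history, for every $x\le\tau_{2D+2}$. If $a$ is light, a step $y\in V_q\setminus O_a$ belongs to $V_a$ exactly when $a$ has a vacant tick strictly between the two neighbors of $y$ in $V_q$. For $y\le\tau_{2i}$, the later neighbor is at most $\tau_{2i+2}$. Hence $V_a\cap[1,\tau_{2i}]$ is determined by $V_q\cap[1,\tau_{2i+2}]$ and the history.

The path has at most $D$ light nodes, so $V_v\cap[1,\tau_2]$ is determined. This set contains $N_v(t)$.
\end{proof}

\subsection{Algorithm}

Choose $\Lambda=O(\log D)$ with $\Lambda\ge4$ and
\begin{equation}\label{eq:lambda}
1792\,D(2D+3)\,e^{-\Lambda/16}\le\tfrac12 .
\end{equation}
At step $t$, first serve the requests at occupied leaves. Let $e_v$ be the earliest deadline of a pending request in $\T_v$, or $\infty$ if there is none. Define
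\[
F_v(h)=\Pr[N_v(t)\le h\mid\G_t].
\]
Thus $F_v(t)=0$ and $F_v(\infty)=1$. If $a$ is an ancestor of $v$, then $e_a\le e_v$ and $F_a\ge F_v$.

\paragraph{Stage I: Labels.}
For each top $r$ with $e_r=t$, label the nodes $z\in\T_r$ from the top down. Put $d(z)=0$ if $F_r(e_z)\le1/8$. Otherwise put
\begin{equation}\label{eq:label}
d(z)=\min_a\big\{d(a)+F_a(e_z)-F_a(e_a)\big\},
\end{equation}
where $a$ ranges over the light proper ancestors of $z$ in $\T_r$ with $F_a(e_z)\le1/2$. An empty minimum is $\infty$. All nodes outside these subtrees have label $\infty$.

\paragraph{Stage II: Orders.}
Draw an independent exponential variable $\xi_t$ of rate $\Lambda$. For each top $r$ with $e_r=t$, order $\{z\in\T_r:d(z)\le\xi_t\}$.

\paragraph{Feasibility.}
Labels do not decrease down $\T_r$. To see this, let $p$ be the parent of $z$, so that $e_p\le e_z$. If $F_r(e_z)\le1/8$, then $d(p)=0$. Otherwise the minimizer in~\eqref{eq:label}, if there is one, is either $p$ or is also available to $p$, and in both cases $d(p)\le d(z)$. Each order is therefore a subtree containing its top.

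A vacant leaf with a request due at $t$ has label $0$, so all deadlines are met. A node with no pending request in its subtree has label $\infty$.

\subsection{Competitive Analysis}

Let $e_v^+$ be the value of $e_v$ after the orders of step $t$. Let $I_v^-(t)$ and $I_v^+(t)$ be the indicators of $N_v(t)\le e_v$ and $N_v(t)\le e_v^+$, respectively. Then $I_v^-(t)\le I_v^+(t)$. Since $\xi_t$ is independent of the scenario,
\begin{equation}\label{eq:gain}
\E[I_v^+(t)-I_v^-(t)\mid\G_t,\xi_t]=F_v(e_v^+)-F_v(e_v).
\end{equation}

\begin{lemma}\label{lem:monotone}
If $t\notin V_v$, then $I_v^+(t-1)\le I_v^-(t)$.
\end{lemma}
\begin{proof}
We have $N_v(t)=N_v(t-1)$. By Lemma~\ref{lem:reference}(ii), every request released in $\T_v$ at step $t$ has deadline at least $N_v(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aggregation}(b)]
An order with top $r$ contains every leaf $z\in\T_r$ with $F_r(e_z)\le1/8$. Hence $F_r(e_r^+)>1/8$, while $F_r(e_r)=0$. By~\eqref{eq:gain}, the expected number of these orders is at most eight times the expected number of steps at which $r$ is a top and $I_r^+>I_r^-$.

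Split the steps at which $r$ is a top into runs, starting a new run at each step that is not idle. Idle steps are not visits. By Lemma~\ref{lem:monotone}, each run contains at most one increase. Each run begins at an event of $r$ or at a step at which $p$ becomes occupied.
\end{proof}

We prove part (a) with $L=12\Lambda$, by induction on the depth of $u$. Fix a light node $u$ and a stopping time $\sigma$, and condition on $\G_\sigma$ throughout. Let $P$ be the set of steps in the $u$-period from $\sigma$ at which $u$ is vacant. It is either empty or an interval starting at $\sigma$. Whether $t\in P$ is $\G_t$-measurable.

List the values $I_u^-(t),I_u^+(t)$ for $t\in P$ in chronological order. By Lemmas~\ref{lem:reference}(iii) and~\ref{lem:monotone}, this list decreases at most twice. Consequently, in every outcome,
\begin{equation}\label{eq:few}
\text{the list increases at most three times and changes at most five times.}
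\end{equation}

Call a step $t\in P$ with $d(u)<\infty$ \emph{regular} if $F_u(e_u)\le1/4$, and \emph{critical} otherwise. We show that each kind of step contributes at most $6\Lambda$ orders containing $u$ in expectation.

\subsubsection{Bounding the Orders at Regular Steps}

\begin{lemma}
In expectation, $u$ is ordered at no more than $6\Lambda$ regular steps.
\end{lemma}
\begin{proof}
Suppose that $u$ is ordered at a regular step $t$. If $F_u(e_u^+)\le1/2$, then $e_u^+=e_z$ for some leaf $z$ below $u$ that was not ordered. By~\eqref{eq:label},
\[
\xi_t<d(z)\le d(u)+F_u(e_u^+)-F_u(e_u).
\]
If instead $F_u(e_u^+)>1/2$, then $F_u(e_u^+)-F_u(e_u)>1/4$. In both cases,
\[
F_u(e_u^+)-F_u(e_u)\ge\min\{\xi_t-d(u),\,1/4\}.
\]
Given $\G_t$ and given that $u$ is ordered, $\xi_t-d(u)$ is exponential of rate $\Lambda$. So the right-hand side has mean $(1-e^{-\Lambda/4})/\Lambda\ge1/(2\Lambda)$. Now combine~\eqref{eq:gain} and~\eqref{eq:few}.
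\end{proof}

\subsubsection{Bounding the Orders at Critical Steps}

\begin{lemma}\label{lem:witness}
At a critical step $t$ there are a light proper ancestor $a$ of $u$ and a time $h$, both determined by $\G_t$, such that
\[
d(u)\ge d(a)+\tfrac1{16},\qquad
\Pr[N_a(t)>h\mid\G_t]\ge\tfrac12,\qquad
\Pr[N_a(t)>h,\ N_u(t)\le e_u\mid\G_t]\le\tfrac1{16}.
\]
\end{lemma}
\begin{proof}
Let $r$ be the top above or at $u$. Following the minimizers in~\eqref{eq:label} gives a descending chain of light nodes $a_0,\dots,a_m=u$. It satisfies $F_r(e_{a_0})\le1/8$ and $d(a_0)=0$. For $i<m$ it satisfies $F_{a_i}(e_{a_{i+1}})\le1/2$ and
\begin{equation}\label{eq:hop}
d(a_{i+1})-d(a_i)=\Pr[e_{a_i}<N_{a_i}(t)\le e_{a_{i+1}}\mid\G_t].
\end{equation}
Since $F_{a_{i+1}}\le F_{a_i}$, induction along the chain gives $F_u(e_u)\le1/8+d(u)$. As the step is critical, $d(u)>1/8$.

Let $j<m$ be the last index with $d(u)-d(a_j)\ge1/16$. Put $a=a_j$ and $h=e_{a_{j+1}}$. The first two inequalities hold by construction.

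For the third, suppose that $N_a(t)>h$ and $N_u(t)\le e_u$. The inequality $N_{a_i}(t)>e_{a_i}$ then holds for $i=j+1$ and fails for $i=m$. For the last $i$ at which it holds,
\[
e_{a_i}<N_{a_i}(t)\le N_{a_{i+1}}(t)\le e_{a_{i+1}}.
\]
By~\eqref{eq:hop} and a union bound over $j<i<m$, this has probability at most $d(u)-d(a_{j+1})<1/16$.
\end{proof}

We call $a$ the \emph{witness} of the critical step. Now fix a light proper ancestor $a$ of $u$, and cover the critical steps with witness $a$ by disjoint \emph{blocks} $[t_i,t_i']$, as follows. The step $t_i$ is the first such step that is not yet covered. The step $t_i'$ is the $(2D+2)$-th event of $a$ after $t_i$, or $T$ if there is none. All of these are stopping times. Also $t_i<t_i'$, because step $T$ is never critical.

\begin{lemma}\label{lem:blocks}
The expected number of blocks is at most $1792$.
\end{lemma}
\begin{proof}
Let $Z_s=I_u^-(t_i)$ for $t_i\le s<t_{i+1}$, where the last value is kept until the end, and let $Z_s=0$ before $t_1$. By~\eqref{eq:few}, $Z$ changes at most six times. Put $z_s=\E[Z_s\mid\G_s]$. Lemma~\ref{lem:learning}, with updates at the endpoints of the blocks, gives
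\[
\E\sum_i(z_{t_i}-z_{t_i'})^2\le7.
\]

Fix a block and condition on $\G_{t_i}$. Let $A$ be the set of outcomes with $N_a(t_i)>h$, where $h$ is given by Lemma~\ref{lem:witness}. By Lemma~\ref{lem:reference}(iv), $A$ is $\G_{t_i'}$-measurable. Therefore
\[
\E[z_{t_i'}\mathbf 1_A]=\E[I_u^-(t_i)\mathbf 1_A]\le\tfrac1{16}.
\]
On the other hand, $z_{t_i}=F_u(e_u)>1/4$ and $\Pr[A]\ge1/2$. Hence $\E[(z_{t_i}-z_{t_i'})\mathbf 1_A]\ge1/16$, and so $\E[(z_{t_i}-z_{t_i'})^2]\ge1/256$. The expected number of blocks is thus at most $7\cdot256$.
\end{proof}

Each block is covered by at most $2D+3$ $a$-periods, which start at $t_i$ and at the events of $a$ in the block. By the induction hypothesis, each of them contains at most $L$ orders of $a$ in conditional expectation. So in expectation $a$ is ordered at no more than $1792(2D+3)L$ of the critical steps that it witnesses.

At each such step, Lemma~\ref{lem:witness} gives
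\[
\Pr[u\text{ is ordered}\mid\G_t]=e^{-\Lambda d(u)}\le e^{-\Lambda/16}\Pr[a\text{ is ordered}\mid\G_t].
\]
There are fewer than $D$ possible witnesses. By~\eqref{eq:lambda}, the expected number of critical steps at which $u$ is ordered is at most $L/2=6\Lambda$. If $u$ has no light proper ancestor, there are no critical steps at all, which starts the induction. Adding the regular steps gives $12\Lambda=L$. This proves Theorem~\ref{thm:aggregation}.\qed

\appendix

\section{A Fractional Trajectory}\label{app:fractional}

We construct $\F_t$-measurable amounts $y_v(t)\ge0$. The root has amount $k$, and the amounts of the children of any node $p$ sum to at most $y_p$; the remainder stands at $p$. We will prove
\begin{equation}\label{eq:fractional}
y_v(t)\ge1-4\Pr[Y_v(t)=0\mid\F_t],\qquad
\E\sum_{t,v}w_v|\Delta y_v|\le O(\log k)\Big(\E[\OPT]+k\sum_vw_v\Big).
\end{equation}
Here $\Delta$ denotes the change from step $t-1$ to step $t$.

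The design follows~\cite{OAI26}: convex functions of rank probabilities, slack that depends on subtree sizes, slowly changing proportions, and a separate rule for a dominant child. We use polynomial rank functions.

\paragraph{Rank statistics.}
For $1\le j\le k$, let $x_{v,j}=\Pr[Y_v(t)<j\mid\F_t]$. Define
\[
M_v=\sum_j(1-x_{v,j})^2,\qquad S_v=\sum_jx_{v,j}(1-x_{v,j})^2,\qquad B_v=M_v+2S_v,
\]
and put $Q_v(\beta)=B_v-\beta S_v$ for $\beta\in[2,3]$. Note that $S_v\le M_v\le k$.

The values $Q_v(2)=M_v$ and $Q_v(3)$ are the expected minima of $Y_v(t)$ over two and three independent samples from the conditional distribution. Minima are superadditive and $Q_v$ is affine in $\beta$. Hence $Q_v(\beta)\ge0$ and
\begin{equation}\label{eq:super}
\sum_{u\text{ child of }p}Q_u(\beta)\le Q_p(\beta).
\end{equation}

Put $K=\ln(4k)$, $\eps=1/(1000K)$, and $\Gamma_v=k+\E\sum_t|\Delta Y_v|$. Then $\sum_vw_v\Gamma_v\le\E[\OPT]+k\sum_vw_v$. Apply Lemma~\ref{lem:learning} to the indicators of $Y_v(t)<j$. Along any online sequence of updates, the increments $h$ of the vector $x_v$ satisfy $\E\sum\|h\|_2^2\le\Gamma_v$. We use this three times. The estimates below start at their exact values.

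\begin{enumerate}[label=(E\arabic*)]
\item Keep an estimate $\mu_v$, and reset it to $M_v$ whenever $M_v\notin[\mu_v/1.01,\,1.01\mu_v]$. Since $\sqrt{M_v}=\|\mathbf 1-x_v\|_2$, each reset has $\|h\|_2^2=\Omega(\mu_v^{\rm old}+\mu_v^{\rm new})$. The sum of $\mu_v^{\rm old}+\mu_v^{\rm new}$ over all resets therefore has expectation $O(\Gamma_v)$.

\item Keep an estimate $\tilde B_v$, and reset it to $B_v$ whenever $J:=|B_v-\tilde B_v|>\eps S_v$. The function $(1-x)^2(1+2x)$ has derivative $-6x(1-x)$, and its second derivative is at most $6$ in absolute value. At a reset, Taylor expansion around the new vector and Cauchy--Schwarz give
\[
J\le6\sqrt{S_v}\,\|h\|_2+3\|h\|_2^2\le6\sqrt{J/\eps}\,\|h\|_2+3\|h\|_2^2 .
\]
Thus $J=O(\|h\|_2^2/\eps)$, and $\E\sum_t|\Delta\tilde B_v|=O(K\Gamma_v)$. Also $\tilde B_v\le4M_v$.

\item We have $\E\sum_t\big|\E[\Delta S_v\mid\F_{t-1}]\big|=O(\Gamma_v)$. To see this, expand $S_v$ around $x_v(t-1)$. The linear term has conditional mean $O(\E[|\Delta Y_v|\mid\F_{t-1}])$ in absolute value, and the remainder is $O(\|\Delta x_v\|_2^2)$.
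\end{enumerate}

\paragraph{Allocation.}
A node is \emph{active} if it and all its ancestors have $\mu\ge1/2$. Inactive nodes receive $0$, and the root receives $k$.

Let $p$ be active, and let $A$ be the set of its active children. A child $u\in A$ is \emph{dominant} if $\mu_u\ge\frac23\mu_p$, and \emph{ordinary} otherwise. By~\eqref{eq:super}, at most one child is dominant. Put $S=\sum_{u\in A}S_u$ and $\rho_u=S_u/S$, with $\rho_u=0$ if $S=0$. For an ordinary child $u$, put
\[
\ell_u=\ln(\mu_p/\mu_u)\in[\ln\tfrac32,\,K],\qquad
\eps_u=\frac{\ell_u}{50K}\ge8\eps,\qquad
\delta_u=\frac{e^{-2\ell_u}}{10}.
\]

We say that $p$ \emph{restarts} when $\mu$ is reset at $p$ or at an ancestor of $p$, or when $p$ gains, loses, or changes its dominant child. For each ordinary $u$ we keep an estimate $s_u$. It is set to $\rho_u$ initially, when $p$ restarts, and when $\mu_u$ is reset. It is also \emph{refreshed} to $\rho_u$ whenever $|s_u-\rho_u|>\eps_u(\rho_u+\delta_u)/4$. The share $r_u=((1+2\eps_u)s_u-\eps_u\delta_u)_+$ then satisfies
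\begin{equation}\label{eq:share}
(1+\eps_u)\rho_u-2\eps_u\delta_u\le r_u\le(1+3\eps_u)\rho_u .
\end{equation}
In particular, $\sum r_u\le1.1$. We also have $\sum s_u\le2$ and $\sum\delta_u\le1$.

Let $g=(\sum_{u\in A}\tilde B_u-y_p)_+$ be the deficit at $p$. The ordinary children $u$ and the dominant child $c$ receive
\[
y_u=\tilde B_u-r_ug,\qquad
y_c=\min\Big\{\tilde B_c,\ y_p-\sum_{u\text{ ordinary}}y_u\Big\}.
\]
At step $0$ this gives the initial configuration.

\paragraph{Feasibility.}
For active $v$, let $\beta_v=2+\ln(k/M_v)/K\in[2,3]$. We prove from the root down that $y_v\ge Q_v(\beta_v)$, and that the children of $v$ receive at most $y_v$ in total. At the root, $Q=k$.

Assume the lower bound at $p$. By~\eqref{eq:super},
\begin{equation}\label{eq:deficit}
g\le\sum_{u\in A}\big(\tilde B_u-Q_u(\beta_p)\big)\le(\beta_p+\eps)S .
\end{equation}
For ordinary $u$, \eqref{eq:share} and~\eqref{eq:deficit} give $y_u\ge B_u-(\beta_p+11\eps_u)S_u$. This is at least $Q_u(\beta_u)$, because $\beta_u-\beta_p\ge\ell_u/(2K)$.

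If $g=0$, the remaining claims are immediate, since $\tilde B_c\ge Q_c(\beta_c)$. So assume $g>0$, which implies $S>0$. Let $\lambda=\sum\rho_u$ and $\eta=\sum M_u/M_p\le1$, where both sums range over the ordinary children. Since $\ell e^{-\ell}\le1/e$, we have $2\eps_u\delta_u\le2\eps M_u/M_p$. Then~\eqref{eq:share} gives
\begin{equation}\label{eq:left}
1-\sum r_u\le1-(1+8\eps)\lambda+2\eps\eta\le(1+2\eps\eta)(1-\lambda)-6\eps\lambda .
\end{equation}
If there is no dominant child, then $\lambda=1$. Hence $\sum r_u\ge1$ and $\sum y_u\le y_p$.

If $c$ is dominant, the children receive at most $y_p$ by the definition of $y_c$. Write $\tilde B_c-Q_c(\beta_p)=\kappa S_c$, with $|\kappa-\beta_p|\le\eps$. The first inequality in~\eqref{eq:deficit} gives $g\le(\kappa+2\eps\lambda)S$. Multiplying by~\eqref{eq:left} yields $(1-\sum r_u)g\le(1+2\eps\eta)\kappa S_c$. Therefore
\[
y_p-\sum y_u=\tilde B_c-\Big(1-\sum r_u\Big)g\ge Q_c(\beta_p)-2\eps\eta\kappa S_c\ge Q_c(\beta_c).
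\]
The last step uses $M_c\le(1-\eta)M_p$, which gives $\beta_c-\beta_p\ge\eta/K$. This completes the induction.

For active $v$ we get $y_v\ge Q_v(3)\ge(1-x_{v,1})^3\ge1-3x_{v,1}$. For inactive $v$ we have $(1-x_{v,1})^2\le M_v\le0.51$, so $x_{v,1}\ge1/4$. This proves the first part of~\eqref{eq:fractional}. Note also that $0\le y_v\le4M_v$ for all $v$.

\paragraph{Cost analysis.}
If $p$ restarts at step $t$, let $R_p(t)=M_p(t-1)+M_p(t)$. Otherwise let $R_p(t)$ be the sum of $M_u(t-1)+M_u(t)$ over the children $u$ whose estimate $\mu_u$ is reset at $t$. Write $w_p'$ for the length of the edges below $p$. We claim that
\begin{equation}\label{eq:restart}
\E\sum_{t,p}w_p'R_p(t)=O\Big(\sum_vw_v\Gamma_v\Big).
\end{equation}
Indeed, the sizes on each level of $\T_v$ sum to at most $M_v$. So the restarts inside $\T_v$ caused by a reset of $\mu_v$ contribute $O(w_v(\mu_v^{\rm old}+\mu_v^{\rm new}))$. The reset contributes at most the same order at the parent $p$, because it can affect dominance only if $\mu_v^{\rm old}$ or $\mu_v^{\rm new}$ is at least $\frac23\mu_p$. Now apply (E1).

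Let $H_p(t)=S\sum|\Delta s_u|$, where the sum ranges over the refreshes at step $t$. To bound it, use the nonnegative potential
\[
\Psi_p=\sum_{u\text{ ordinary}}\frac1{\eps_u}\Big[Ss_u+(S_u+\delta_uS)\ln\frac2{s_u+\delta_u}\Big],
\]
with $\Psi_p=0$ if $p$ is inactive. It is linear in $(S_u)_{u\in A}$. Its coefficients are nonnegative and $O(K)$, since $\ln(2/\delta_u)=O(\ell_u)$. Initially it is zero. We split each step into three parts.
\begin{itemize}
\item First update the values $S_u$, keeping everything else as it was at step $t-1$. By (E3), the expected increase over all steps is $O(K\sum_u\Gamma_u)$, summed over the children of $p$.
\item Next process restarts and resets. After a restart, $\Psi_p=O(KM_p)$. A reset of $\mu_u$ raises $S$ by at most $M_u$, and the new term of $u$ is $O(K(S_u+\delta_uS))=O(KM_u)$. In either case the increase is $O(KR_p(t))$.
\item Finally perform the refreshes. Refreshing $s_u$ lowers $\Psi_p$ by
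\[
\frac S{\eps_u}\int_{\rho_u}^{s_u}\frac{z-\rho_u}{z+\delta_u}\,dz
\ \ge\ \frac{S\,(s_u-\rho_u)^2}{2\eps_u(\rho_u+\delta_u+|s_u-\rho_u|)}
\ \ge\ \frac{S\,|s_u-\rho_u|}{10}.
\]
\end{itemize}
Hence $\E\sum_tH_p(t)=O(K)\big(\sum_u\Gamma_u+\E\sum_tR_p(t)\big)$.

If $p$ restarts, its children move by at most $4R_p(t)$ in total. Likewise, an ordinary or inactive child whose estimate is reset moves by at most four times its contribution to $R_p(t)$. Every other ordinary child satisfies
\[
\Delta y_u=\Delta\tilde B_u-r_u(t-1)\,\Delta g-g(t)\,\Delta r_u .
\]
Here $g\le4S$, $|\Delta r_u|\le2|\Delta s_u|$, and $|\Delta g|\le|\Delta y_p|+\sum_u|\Delta\tilde B_u|+4R_p(t)$. The dominant child moves by at most $|\Delta y_p|+|\Delta\tilde B_c|$ plus the movement of its siblings. Summing over the children of $p$,
\[
\sum_u|\Delta y_u|\le4|\Delta y_p|+O\Big(\sum_u|\Delta\tilde B_u|+H_p(t)+R_p(t)\Big).
\]
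Multiply by $w_p'$ and sum over $p$ and $t$. The root amount is constant, and $w_p'=w_p/8$ at every other node. So the terms $4|\Delta y_p|$ contribute at most half of the left-hand side. By (E2) and~\eqref{eq:restart}, the rest has expectation $O(K\sum_vw_v\Gamma_v)$. This proves the second part of~\eqref{eq:fractional}.

\section{Rounding the Trajectory}\label{app:rounding}

For a configuration $C$, let $C_v$ be its number of servers in $\T_v$. A random configuration is \emph{balanced} for $y$ if $\E[C_v]=y_v$ and $C_v\in\{\lfloor y_v\rfloor,\lceil y_v\rceil\}$ for all $v$. In that case $\Pr[C_v=0]=(1-y_v)_+$. The following is a version of the rounding in~\cite{BBMN15}.

\begin{lemma}\label{lem:rounding}
If $C$ is balanced for $y$, then it can be coupled with some $C'$ balanced for $y'$ at expected movement cost at most $21m$, where $m=\sum_vw_v|y_v-y_v'|$.
\end{lemma}
\begin{proof}
Consider couplings with $\E[C_v']=y_v'$ for all $v$. Put $J_v=[\lfloor y_v'\rfloor,\lceil y_v'\rceil]$, and define the imbalance as $I=\sum_vw_v\E[\dist(C_v',J_v)]$.

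Moving each server independently along an optimal transport plan from $y$ to $y'$ has expected cost $m$. The function $\dist(\cdot,J_v)$ is affine between consecutive integers, so $\E[\dist(C_v,J_v)]\le|y_v-y_v'|$. This coupling therefore has $I\le2m$. By compactness, some coupling minimizes the expected cost plus $10I$, and the minimum is at most $21m$. We claim that this coupling has $I=0$.

Otherwise, let $v$ be a highest node with $\Pr[C_v'\notin J_v]>0$, and let $p$ be its parent. Take an outcome with $C_v'\notin J_v$, and another in which $C_v'$ lies strictly on the other side of $y_v'$. Name them $\omega,\omega'$ so that $C_v'(\omega)\ge C_v'(\omega')+2$. Passing one unit from the first count to the second lowers the sum of their distances to $J_v$ by at least one.

The counts at $p$ differ by at most one. So $\omega'$ has more servers than $\omega$ in the subtree of some sibling of $v$, or at $p$ itself. Descend from $v$, through nodes whose count is larger in $\omega$, to a node $z$ at which $\omega$ has more servers standing than $\omega'$. In the same way find $z'$ on the other side, with the roles of the outcomes exchanged; possibly $z'=p$.

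On a small probability mass $\zeta$ of each outcome, move a server from $z$ to $z'$ in $\omega$, and from $z'$ to $z$ in $\omega'$. All means are preserved. At each affected node a unit passes from the larger count to the smaller one, so by convexity no term of $I$ grows. Thus $I$ falls by at least $\zeta w_v$. The distance from $z$ to $z'$ is at most $3w_v$, so the cost grows by at most $6\zeta w_v$. This contradicts minimality.
\end{proof}

Apply Lemma~\ref{lem:rounding} at each step to the amounts of Appendix~\ref{app:fractional}, using coins independent of the input. Given $\F_t$, the configuration $C_t$ is then balanced for $y(t)$. Together with~\eqref{eq:fractional}, this proves Lemma~\ref{lem:trajectory}.

\end{document}
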